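\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\AG}{AG}
\DeclareMathOperator{\PG}{PG}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{constr}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{Saturating sets of asymptotically minimum size in vector spaces and asymptotically perfect covering codes}
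\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subset of $\F_q^n$ is $3$-AP saturating if every other vector forms a three-term arithmetic progression with two of its elements. By counting, such a set has at least $\sqrt{2/3}\,q^{n/2}$ elements. We prove that this bound is asymptotically exact for every fixed $q$ of characteristic at least $5$. More generally, the counting bound is asymptotically exact for saturation with respect to any set of translation invariant linear forms, in any number of variables, and with respect to the set of all linear forms. Consequently, over every finite field and for every fixed covering radius, there are linear codes whose covering density tends to $1$. For unrestricted codes the sphere-covering bound is asymptotically exact at all lengths.
\end{abstract}

\section{Introduction}

How small can a subset of a finite vector space be if every vector is a linear combination, of a prescribed type, of a few of its elements? In additive combinatorics this is the question of thin bases and of sets saturating arithmetic progressions. In finite geometry it is the question of small saturating sets and complete caps, and in coding theory it is the question of short covering codes \cite{CHLL,DGMP}. In each setting there is an obvious lower bound, obtained by counting the available combinations. The central problem is whether this bound tells the truth.

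Csajb\'ok and Nagy \cite{CN} introduced a common framework for such questions. We use it with an arbitrary number $R\ge2$ of summands.

\begin{definition}
Let $\emptyset\ne W\subseteq(\F_q^*)^R$. A \textbf{$W$-combination} of a set $A\subseteq\F_q^n$ is a vector $w_1a_1+\dots+w_Ra_R$, where $w\in W$ and $a_1,\dots,a_R\in A$ are distinct. The set $A$ is \textbf{$W$-saturating} if every vector outside $A$ is a $W$-combination of $A$. The minimum size of such a set is denoted by $\sat(W,\F_q^n)$.
\end{definition}

These notions do not change if we close $W$ under permutations of the coordinates, so we always assume that $W$ is closed in this sense. For odd $q$, the choice $W=\{(2,-1),(-1,2),(\frac12,\frac12)\}$ gives the \textbf{$3$-AP saturating} sets, whose minimum size is written $\sat(3\text{-AP},\F_q^n)$.

It was shown in \cite{CN} that $\sat(3\text{-AP},\F_p^n)>\sqrt{2/3}\,p^{n/2}$, and that for primes $p\ge5$ this has the right order of magnitude. The constant in the upper bounds of \cite{CN} is $1$ if $n\equiv2\pmod4$ and $-2$ is a non-square, and it is larger in the other cases. For later work on sets which are also progression free, see \cite{CN2,GV}.

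In this paper we determine $\sat(W,\F_q^n)$ asymptotically under a mild condition on $W$.

\begin{definition}
The set $W$ is \textbf{admissible} if $\delta W=W$ holds whenever $\delta\in\F_q^*$ and $W\cap\delta W\neq\emptyset$.
\end{definition}

Every set of translation invariant forms, that is, of vectors with $w_1+\dots+w_R=1$, is admissible. So is the full set $(\F_q^*)^R$. Some condition of this kind is necessary, see Remark \ref{needed}. Our main result is the following.

\begin{theorem}\label{main}
Fix a prime power $q$, an integer $R\ge2$ and an admissible set $W\subseteq(\F_q^*)^R$. Then, as $n\to\infty$,
\[
\sat(W,\F_q^n)=(1+o(1))\left(\frac{R!\,q^n}{|W|}\right)^{1/R}.
\]
\end{theorem}

In particular, all three lower bounds of \cite[Proposition 2.1]{CN} give the correct constant in vector spaces, the first one provided that the characteristic is not $3$.

\begin{corollary}\label{ap}
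For fixed $q$ and $n\to\infty$ the following hold.
\begin{enumerate}[\rm(1)]
\item $\sat(3\text{-}\mathrm{AP},\F_q^n)$ is $(\sqrt{2/3}+o(1))q^{n/2}$ in characteristic at least $5$, and $(\sqrt2+o(1))q^{n/2}$ in characteristic $3$.
\item For $\lambda_1,\lambda_2\in\F_q^*$, the smallest $(\lambda_1,\lambda_2)$-saturating set has size $(1+o(1))q^{n/2}$ if $\lambda_1\ne\lambda_2$, and $(\sqrt2+o(1))q^{n/2}$ if $\lambda_1=\lambda_2$.
\item For $q\ge3$, the smallest subset of $\AG(n,q)$ whose secants cover the space has size $(\sqrt{2/(q-2)}+o(1))q^{n/2}$.
\end{enumerate}
\end{corollary}

The case $W=(\F_q^*)^R$ belongs to coding theory. Let $V_q(n,R)=\sum_{i\le R}\binom ni(q-1)^i$. The \emph{covering density} of a $q$-ary code $C$ of length $n$ and covering radius $R$ is $|C|V_q(n,R)/q^n$. It is at least $1$, with equality for perfect codes. Let $\ell_q(r,R)$ be the smallest length of a linear code over $\F_q$ of codimension $r$ and covering radius at most $R$. This is also the minimum size of an $(R-1)$-saturating set of $\PG(r-1,q)$.

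\begin{theorem}\label{linear}
For every prime power $q$ and every $R\ge2$, as $r\to\infty$,
\[
\ell_q(r,R)=(1+o(1))\frac{(R!\,q^r)^{1/R}}{q-1}.
\]
Equivalently, the covering density of the shortest such codes tends to $1$.
\end{theorem}

If linearity is not required, then we can reach every large length, uniformly in the alphabet.

\begin{theorem}\label{codes}
For every $R\ge2$ and $\eps>0$ there is an $n_0$ with the following property. If $n\ge n_0$, and $q$ is a prime power or $q\ge n_0$, then the $q$-ary Hamming space of length $n$ can be partitioned into at least $V_q(n,R)/(1+\eps)$ codes of covering radius at most $R$. In particular, one of them has covering density at most $1+\eps$.
\end{theorem}

Whether the density can tend to $1$ is a long-standing question, see \cite[Chapter 12]{CHLL} and \cite{KSV}. The answer is yes for $R=1$ and prime powers $q$, by Kabatyanskii and Panchenko \cite{KP}. It is also yes for nonlinear binary codes with $R=2$ along a sparse sequence of lengths, by Struik \cite{Struik}. For general $R$, Krivelevich, Sudakov and Vu \cite{KSV} obtained density $O(R\log R)$.

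For linear codes, direct sums give density about $R^R/R!$ when $R\mid r$; see \cite{DGMP} for many refinements. The binary bounds recorded in \cite{DMPW} include $1.32031$ for $R=2$ and $1.36433$ for $R=3$. Green \cite[Problem 40]{Green} asked whether the optimal density of binary linear codes tends to infinity with $R$. By Theorem \ref{linear} it does not, over any finite field.

The paper is organized as follows. In Section 2 we show that it is enough to saturate almost all vectors, and we prepare a local matching rule. The main difficulty is that a single $R$-tuple has to serve all forms of $W$ at once, and its combinations must not collide with those of other tuples. In Section 3 we construct a distribution whose $R$-fold sums are almost uniform, and in which the tuples competing for the same sum are related in a way that is rare among independent tuples. In Section 4 we use this relation to build the matching rule into extra coordinates, which removes the collisions and proves Theorem \ref{main}. Section 5 is devoted to covering codes.

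\section{Preliminary results}

\subsection{Double counting and a lifting construction}

\begin{prop}\label{count}
Every $W$-saturating set $A\subseteq\F_q^n$ satisfies $q^n\le|A|+|W|\binom{|A|}{R}$. Hence the lower bound in Theorem \ref{main} holds.
\end{prop}

\begin{proof}
As $W$ is closed under permutations, an $R$-element set has at most $|W|$ different $W$-combinations.
\end{proof}

\begin{remark}\label{needed}
Let $\delta\in\F_q^*$ have order $3$ and put $W=\{(1,1),(\delta,\delta)\}$. If $A$ is $W$-saturating, then each orbit $\{x,\delta x,\delta^2x\}$ of size $3$ which avoids $A$ contains at least two sums of distinct elements of $A$. Thus $\binom{|A|}2\ge(\frac23-o(1))q^n$, and the counting bound is not attained.
\end{remark}

The next construction passes to higher dimensions and removes a small exceptional set.

\begin{prop}\label{lift}
Suppose that all but $\delta q^{n_0}$ vectors of $\F_q^{n_0}$ are $W$-combinations of $A_0\subseteq\F_q^{n_0}$. Then for all large $n\equiv n_0\pmod R$,
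\[
\sat(W,\F_q^n)\le\left(|A_0|q^{-n_0/R}+Rq\,\delta^{1/R}\right)q^{n/R}+R^2 .
\]
\end{prop}

\begin{proof}
Write $\F_q^n=\F_q^{n_0}\times\K^R$, where $\K$ is a large extension field of $\F_q$. Choose distinct elements $\theta_a\in\K$ for $a\in A_0$, and put
\[
A_1=\{(a,t,t\theta_a,\dots,t\theta_a^{R-1}):a\in A_0,\ t\in\K\}.
\]
Let $E$ be the set of exceptional vectors in $\F_q^{n_0}$. Vandermonde matrices are invertible, so every vector outside $E\times\K^R$ is a $W$-combination of $A_1$. Also $|A_1|=|A_0|q^{(n-n_0)/R}$.

Suppose $E\neq\emptyset$ and put $\lambda=|E|^{1/R}|\K|=\delta^{1/R}q^{n/R}$. For large $\K$ there is a decomposition $\K^R=Z_1\oplus\dots\oplus Z_R$ over $\F_q$ with $\lambda\le|Z_i|<q\lambda$ for $i\ge2$. Then $|E||Z_1|\le\lambda$. Fix $w\in W$ and put $B_1=w_1^{-1}(E\times Z_1)$ and $B_i=\{0\}\times Z_i$ for $i\ge2$. These sets have at most $Rq\lambda$ elements in total, and each $x\in E\times\K^R$ can be written as $\sum w_ib_i$ with $b_i\in B_i$.

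To make the summands distinct, replace $B_i$ by $B_i+t_i$, where $(t_1,\dots,t_R)$ is a uniformly random solution of $\sum w_it_i=0$. If $R=2$ and $w_1=-w_2$, then the two summands coincide only for $x=0$. Otherwise every difference $t_i-t_j$ is uniform, so the expected number of vectors $x$ with two equal summands is at most $\binom R2$. We fix a suitable choice and add the at most $R^2$ remaining vectors to the set.
\end{proof}

\subsection{A local matching rule}

Two edges of a hypergraph are \emph{adjacent} if they have a common point, and distances between edges refer to this adjacency. A \emph{cycle} of length $t\ge2$ consists of $t$ distinct edges joined cyclically through $t$ distinct points.

\begin{lemma}\label{local}
Let $D\ge1$ and $0<\eps<1$. Let $P$ be a sufficiently large prime power and put $g=\lfloor(1-\eps)P\rfloor$. Then there are positive integers $\rho$ and $j$ with the following property. Take any $g$-regular $D$-uniform hypergraph, possibly infinite, without cycles of length at most $2\rho+1$, and let $N(e)$ be the set of edges within distance $\rho$ of $e$. Then there are sets $T_e\subseteq(\F_P^j)^{N(e)}$ such that
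\begin{enumerate}[\rm(1)]
\item $T_e$ has density at least $1/P$ and is invariant under multiplication by $\F_P^*$;
\item if $e\ne e'$ are adjacent, then no assignment of vectors of $\F_P^j$ to the edges restricts both to an element of $T_e$ and to an element of $T_{e'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
First consider the $g$-regular $D$-uniform hypertree, and give its edges independent uniform times in $[0,1]$. An edge is \emph{accepted} if no adjacent edge with a smaller time is accepted. This recursion follows walks with decreasing times. The probability that such a walk of length $\rho$ starts at a given edge is at most $(Dg)^\rho/(\rho+1)!$, which tends to $0$. So the recursion terminates almost surely.

Fix a point $x$ of an edge $e$ and delete the other edges through $x$. Let $u(t)$ be the probability that, in this branch, $e$ is not accepted before time $t$. A point is covered before time $t$ exactly if one of its edges is accepted before time $t$ in its own branch. Different branches are independent, so
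\[
1-u(t)=\int_0^tu(s)^\kappa\,ds,\qquad\kappa=(D-1)(g-1).
\]
In the whole tree, $x$ remains uncovered with probability $u(1)^g$. This is $0$ for $D=1$. For $D\ge2$ we have $u(t)=(1+(\kappa-1)t)^{-1/(\kappa-1)}$, and so $u(1)^g\le\kappa^{-1/(D-1)}$, which tends to $0$ as $g\to\infty$. Hence for large $P$ an edge is accepted with probability $(1-u(1)^g)/g>1/P$.

Now order the one-dimensional subspaces of $\F_P^j$ linearly, and use the subspace spanned by the vector assigned to an edge as its time. Let $T_e$ consist of those assignments on $N(e)$ in which the vectors are nonzero and pairwise non-proportional, no decreasing walk of length $\rho$ starts at $e$, and the recursion accepts $e$. Under the first two conditions the recursion only inspects $N(e)$.

The ball $N(e)$ is isomorphic to the corresponding ball of the tree. As $j\to\infty$, a random assignment induces a uniformly random order on it with probability tending to $1$. So (1) holds if we choose first $\rho$ and then $j$ large enough. For (2), suppose that $e'$ has the smaller time. The recursion for $e$ then evaluates $e'$ and finds it accepted, so $e$ is rejected.
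\end{proof}

\subsection{Related results and the origin of the tools}

The first step of Proposition \ref{lift} is a simple form of Davydov's $q^m$-concatenating construction, see \cite{DGMP}. The computation in Lemma \ref{local} is the branching process analysis of random greedy packing, as in Spencer \cite{Spencer}.

In Section 3 we distribute the lines through the origin of a plane over the cosets of a subgroup, which resembles McFarland's difference sets \cite{McF}. We also use the fact that a nearly complete graph can be a union of large induced matchings, a phenomenon found by Birk, Linial and Meshulam \cite{BLM} and by Alon, Moitra and Sudakov \cite{AMS}. The idea that a sum should reveal prescribed information about its summands and hide the rest comes from additive randomized encodings \cite{HIKR}. The concatenation in Section 5 follows Blokhuis and Lam \cite{BL} and Kabatyanskii and Panchenko \cite{KP}. We prove all the statements that we need from these sources.

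\section{A construction with almost uniform sums}

The set $W$ plays no role in this section. We prove the following.

\begin{prop}\label{soft}
For every $\eta>0$ there are a finite $\F_q$-space $G_1$, a finite probability space $(X,\mu)$ with a measure preserving action of $\F_q^*$, a map $\pi:X\to G_1$, finite sets $\supp u$ for $u\in X$, and a family $\cG\subseteq X^R$ with the following properties. We have $\pi(\delta u)=\delta\pi(u)$ and $\supp\delta u=\supp u$ for $\delta\in\F_q^*$. Moreover, if $\cG_x$ denotes the set of tuples in $\cG$ with $\sum\pi(u_i)=x$, then
\begin{enumerate}[\rm(1)]
\item $\mu^R(\cG)\ge1-\eta$, and $\mu^R(\cG_x)\le(1+\eta)/|G_1|$ for every $x\in G_1$;
\item there are sets $S(x)$ such that the supports of the members of any tuple in $\cG_x$ partition $S(x)$;
\item if $u\in X$ and $\supp u\subseteq S(x)$, then the tuples in $\cG_x$ having a member whose support is disjoint from $\supp u$ have measure at most $\eta/|G_1|$.
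\end{enumerate}
\end{prop}

We choose a power $Q$ of $q$, an integer $k$ and an $\F_q$-space $H$, each large in terms of the previous choices. Let $m$ be the least integer with $\bigl(\binom mR(q-1)^R\bigr)^k\ge Q|H|$.

A \emph{label} is a $k\times m$ matrix over $\F_q$ with exactly one nonzero entry in each row. Let $\Xi$ be the set of $k\times m$ matrices with exactly $R$ nonzero entries in each row. The support of a matrix is the set of positions of its nonzero entries. A \emph{splitting} of $\xi\in\Xi$ is an ordered $R$-tuple of labels with sum $\xi$. In a uniformly random splitting, the $R$ nonzero entries of each row are given to the $R$ labels by a uniform permutation, independently for different rows.

Note that $|\Xi|\ge Q|H|$. As $|H|\to\infty$, we have $m\to\infty$ and $|\Xi|/|H|\to Q$. Fix a set $\cT$ containing one nonzero vector from each one-dimensional subspace of $H$.

\begin{lemma}\label{hash}
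There are a linear map $\Theta:\F_q^{k\times m}\to H$ and sets $\Xi_h\subseteq\Xi\cap\Theta^{-1}(h)$, $h\in\cT$, such that each $\Xi_h$ consists of at most $Q$ matrices with pairwise disjoint supports, and the average of $|\Xi_h|$ is at least $Q-2\sqrt Q$.
\end{lemma}

\begin{proof}
Choose $\Theta$ uniformly at random. Non-proportional matrices have independent images, and distinct proportional matrices cannot both be mapped to $h\ne0$. Hence $n_h=|\Xi\cap\Theta^{-1}(h)|$ has mean $\lambda_0=|\Xi|/|H|\ge Q$ and variance at most $\lambda_0$. So the expectation of $\min(n_h,Q)$ is at least $Q-\sqrt{\lambda_0}$.

The support of a given matrix of $\Xi$ meets at most $kR^2|\Xi|/m$ other supports. The expected number of pairs in $\Xi\cap\Theta^{-1}(h)$ with intersecting supports is therefore at most $kR^2\lambda_0^2/m$, which tends to $0$. Delete one member of each such pair, and keep at most $Q$ of the remaining matrices.
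\end{proof}

Call $\xi\in\Xi$ \emph{chosen} if it is a scalar multiple of a member of some $\Xi_h$. For large $H$, at least a $1-3/\sqrt Q$ fraction of $\Xi$ is chosen.

\begin{constr}\label{lines}
For each $h\in\cT$, assign distinct one-dimensional $\F_Q$-subspaces $L_\xi$ of $\F_Q^2$ to the matrices $\xi\in\Xi_h$. Put $Y=(\F_Q^2)^{\cT}$. For a label $\ell$ let $Y_\ell=\prod_{h\in\cT}Y_{\ell,h}$, where
\[
Y_{\ell,h}=\begin{cases}
L_\xi&\text{if $\xi\in\Xi_h$ agrees on $\supp\ell$ with a nonzero multiple of $\ell$,}\\
\F_Q^2&\text{if there is no such $\xi$.}
\end{cases}
\]
Let $X=\{(\ell,y):y\in Y_\ell\}$, and let $\mu$ be obtained by choosing first $\ell$ and then $y\in Y_\ell$ uniformly. Put $G_1=H\times Y$, $\pi(\ell,y)=(\Theta\ell,y)$ and $\supp(\ell,y)=\supp\ell$.
\end{constr}

The definition of $Y_{\ell,h}$ is unambiguous because the supports in $\Xi_h$ are disjoint. Since $Y_{\delta\ell}=Y_\ell$, scalar multiplication acts on $X$ and preserves $\mu$.

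\begin{proof}[Proof of Proposition \ref{soft}]
Put $B=Q^{q^R}$ and $\gamma=(1-1/R)^k$. Let $\xi$ be a multiple of $\xi_0\in\Xi_h$, and define
\[
C_\xi=\{\Theta\xi\}\times\{y\in Y:y_h\in L_{\xi_0}\}.
\]
Fix a splitting $\boldsymbol\ell=(\ell_1,\dots,\ell_R)$ of $\xi$. Conditional on these labels, $\sum\pi(u_i)$ is uniform on $\{\Theta\xi\}\times\sum_iY_{\ell_i}$.

For $h'\in\cT$, the space $\sum_iY_{\ell_i,h'}$ is the whole plane unless all its summands are the same line. As the labels have disjoint supports, the latter happens exactly when
\begin{equation}\label{side}
c_1\ell_1+\dots+c_R\ell_R\in\Xi_{h'}\quad\text{for some }c\in(\F_q^*)^R .
\end{equation}
At $h'=h$ this gives the line $L_{\xi_0}$. Call $h'\ne h$ a \emph{side index} of $\boldsymbol\ell$ if \eqref{side} holds. The vector $c$ is then non-constant, and there are at most $q^R$ side indices. Thus $\sum\pi(u_i)$ has a density $f_{\boldsymbol\ell}$ with respect to the uniform distribution on $C_\xi$. This density depends only on the coordinates at the side indices, has mean $1$, and is at most $B$.

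Let $f_\xi$ be the average of $f_{\boldsymbol\ell}$ over all splittings of $\xi$. We claim that
\begin{equation}\label{var}
\operatorname{Var}(f_\xi)\le Bq^{2R}\gamma .
\end{equation}
If $\boldsymbol\ell$ and $\boldsymbol\ell'$ have no common side index, then $f_{\boldsymbol\ell}$ and $f_{\boldsymbol\ell'}$ are independent. In any case their product has mean at most $B$. Suppose that $h'$ is a common side index. The two matrices in \eqref{side} have the same support, so they are the same member of $\Xi_{h'}$. Hence $\sum c_i\ell_i=\sum c_i'\ell_i'$ for some $c,c'$ with $c$ non-constant. For fixed $c,c',\boldsymbol\ell'$ and a random splitting $\boldsymbol\ell$, this equation holds in a given row with probability at most $1-1/R$. So a common side index exists with probability at most $q^{2R}\gamma$, and \eqref{var} follows.

Let $\cG$ consist of the tuples $(u_1,\dots,u_R)$ for which
\begin{itemize}
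\item the labels have disjoint supports, and their sum $\xi$ is chosen, say a multiple of a member of $\Xi_h$;
\item the vector $x=\sum\pi(u_i)$ has $y_h\ne0$, and $f_\xi(x)\le1+\eta$.
\end{itemize}
The supports fail to be disjoint with probability at most $kR^2/m$. If they are disjoint, then $\xi$ is uniform in $\Xi$ and the splitting is uniform. So $\xi$ fails to be chosen with probability at most $3/\sqrt Q$. For a chosen $\xi$, we have $y_h=0$ with probability $1/Q$. Finally, $f>1+\eta$ implies $f\le(1+1/\eta)(f-1)$. So by \eqref{var}, the last condition fails with probability at most $(1+1/\eta)(Bq^{2R}\gamma)^{1/2}$. By the order of our choices, $\mu^R(\cG)\ge1-\eta$.

If $\cG_x\neq\emptyset$, then $x$ determines $\xi$. Indeed, its $H$-component gives $h$ and the scalar, and the line spanned by $y_h$ gives the member of $\Xi_h$. This proves (2) with $S(x)=\supp\xi$. The labels have sum $\xi$ with probability at most $1/|\Xi|$, and $|\Xi||C_\xi|\ge Q|H|\cdot|Y|/Q=|G_1|$. Hence $\mu^R(\cG_x)\le f_\xi(x)/|G_1|$, which completes (1).

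In (3), $\supp u$ contains one position of $\supp\xi$ from each row. The proportion of splittings in which some label avoids all these positions is at most $R\gamma$. As $f_{\boldsymbol\ell}\le B$, the tuples in question have measure at most $BR\gamma/|G_1|\le\eta/|G_1|$.
\end{proof}

\section{Saturating sets in vector spaces}

Let $W$ be admissible. Put $\Gamma=\{\delta\in\F_q^*:\delta W=W\}$ and $D=|W|/|\Gamma|$. Vectors of $W$ from different $\Gamma$-orbits are not proportional.

Fix $0<\eps<1/10$. We make the following choices, in this order.
\begin{itemize}
\item A large power $P$ of $q$, and the numbers $g,\rho,j$ of Lemma \ref{local}.
\item A small $\eta>0$, and the objects of Proposition \ref{soft}.
\item An $\F_q$-space $H'$ of large dimension.
\end{itemize}
Put $G_2=G_1\times H'$, and let $K$ be the largest integer such that
\[
\lambda:=|W|\binom KR\Big/|G_2|\le\frac g{1+\eta}.
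\]
Asymptotic notation in this section refers to $\dim H'\to\infty$. Thus $|H'|$ has order $K^R$, and we may assume
\begin{equation}\label{lambda}
(1-2\eps)P\le\lambda\le(1-\eps)P .
\end{equation}

\subsection{A sparse random sample}

For $v\in\{1,\dots,K\}$ we will choose $u_v\in X$ and $z_v\in H'$, and put $b_v=(\pi(u_v),z_v)\in G_2$. We call the numbers $v$ \emph{indices}. For a set $e=\{v_1<\dots<v_R\}$ of indices and $w\in W$, write $w(e)=\sum w_ib_{v_i}$. The $\Gamma$-orbits of the vectors $w(e)$ are the \emph{points} of $e$.

\begin{lemma}\label{sample}
There are a choice of the pairs $(u_v,z_v)$ and a family $\cH$ of at least $(1-\eps)\binom KR$ sets of $R$ indices with the following properties.
\begin{enumerate}[\rm(a)]
\item For $e\in\cH$, the vectors $b_v$, $v\in e$, are distinct, and the sets $\supp u_v$, $v\in e$, are pairwise disjoint. The vectors $w(e)$, $w\in W$, are nonzero and distinct, so $e$ has exactly $D$ points.
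\item Regarded as a $D$-uniform hypergraph on the points, $\cH$ has maximum degree at most $g$ and no cycle of length at most $2\rho+1$.
\item If distinct edges $e,e'\in\cH$ have distance at most $2\rho$ in this hypergraph, then $\supp u_v$ meets $\supp u_{v'}$ for all $v\in e$ and $v'\in e'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the $u_v$ according to $\mu$ and the $z_v$ uniformly, all independently. Any $t$ linearly independent linear equations in the $z_v$ hold with probability at most $|H'|^{-t}=O(K^{-Rt})$.

Call $e$ \emph{good} if it satisfies (a) and $(w_1u_{v_1},\dots,w_Ru_{v_R})\in\cG$ for all $w\in W$. As $\mu$ is invariant under scalars, $e$ fails to be good with probability at most $|W|\eta+o(1)$. We start with the hypergraph of good sets and delete edges for four reasons. Put $L=2\rho+1$.

\smallskip
\emph{Large degrees.} For $0\ne x\in G_2$, let $n_x$ count the pairs $(e,w)$ with $w(e)=x$ and $(w_iu_{v_i})_i\in\cG$. The degree of the point $\Gamma x$ is at most $n_x$. By Proposition \ref{soft}(1), the mean of $n_x$ is at most $(1+\eta)\lambda\le g$.

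Pairs on disjoint index sets are independent. Two distinct pairs $(e,w)$ and $(e,\delta w)$ cannot both be counted. There are $O(K^{2R-1})$ other choices of two distinct pairs with a common index, and each is counted with probability $O(K^{-2R})$. So the variance of $n_x$ is at most $g+o(1)$, and the expected excess of $n_x$ over $g$ is at most $\sqrt{g+1}$. There are at most $|G_2|/|\Gamma|=D\binom KR/\lambda$ points. Hence reducing all degrees to at most $g$ costs at most $(3D/\sqrt g)\binom KR$ edges in expectation.

\smallskip
\emph{Nearby edges with a common index.} Consider sequences $e_0,\dots,e_t$ of distinct edges, $1\le t\le L$, in which consecutive edges are adjacent and $e_0,e_t$ are the only two edges with a common index. The adjacencies give $t$ equations of the form $w(e_{i-1})=w'(e_i)$. They are independent: an index of $e_0\setminus e_t$ occurs only in the first equation, and each later equation involves a new edge disjoint from $e_1$ and from the edges in between. Such a sequence uses at most $R(t+1)-1$ indices, so the expected number of these sequences is $O(K^{R-1})$.

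Delete an edge from each of them. By considering a closest pair, we see that distinct remaining edges within distance $L$ have no common index.

\smallskip
\emph{Short cycles.} It now suffices to treat cycles of length $t\le L$ whose edges have no common indices. Each edge enters the equations of such a cycle through two forms from different $\Gamma$-orbits, and these forms are not proportional. So the $t$ equations are independent. They involve $Rt$ indices, so the expected number of these cycles is $O(1)$. Delete an edge from each.

\smallskip
\emph{Violations of \textup{(c)}.} It suffices to treat sequences $e_0,\dots,e_t$ of good sets without common indices, $1\le t\le L$, in which consecutive edges are adjacent, and $\supp u_v\cap\supp u_{v'}=\emptyset$ for some $v\in e_0$ and $v'\in e_t$. By Proposition \ref{soft}(2), the union of the supports is the same for all edges of such a sequence.

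Expose the edges one after the other. Each has $D$ points, and the expected number of good sets on unexposed indices through a given point is at most $g$. At the last step, Proposition \ref{soft}(3) applies to each $u_v$ with $v\in e_0$, and replaces $g$ by $R\eta g$. So the expected number of these sequences is at most $LR\eta(Dg)^L\binom KR$. Delete an edge from each.

\smallskip
The expected proportion of $R$-sets that are lost is at most
\[
|W|\eta+3D/\sqrt g+LR\eta(Dg)^L+o(1).
\]
This is less than $\eps$, by the order of our choices.
\end{proof}

\subsection{Removing the collisions}

Fix $\cH$ as in Lemma \ref{sample}. Extend it to a $g$-regular hypergraph by attaching pendant trees at the points of smaller degree. This creates no cycles and does not change distances in $\cH$. Take the sets $N(e)$ and $T_e$ of Lemma \ref{local}. All the balls $N(e)$ have the same size $\nu$. Put $\cF=\bigcup_{e\in\cH}N(e)$.

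We say that an index $v$ is \emph{free} at $f\in\cF$ if there is no $e\in\cH$ with $v\in e$ and $f\in N(e)$. The next lemma is the purpose of Section 3.

\begin{lemma}\label{free}
\begin{enumerate}[\rm(1)]
\item For each index $v$, the sets $N(e)$ with $v\in e\in\cH$ are pairwise disjoint.
\item If $e\in\cH$ and $f\in\cF\setminus N(e)$, then some index of $e$ is free at $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that distinct edges $e,e'$ contain $v$ and that $N(e)$ meets $N(e')$. By (c), $\supp u_v$ meets $\supp u_{v'}$ for any $v'\in e'\setminus\{v\}$. This contradicts (a) for $e'$, and proves (1).

Suppose that every $v\in e$ lies in an edge $e_v\in\cH$ with $f\in N(e_v)$. These edges have distance at most $2\rho$ from each other. If $e_v\ne e_{v'}$, then by (c) the supports of $u_v$ and $u_{v'}$ meet, contradicting (a) for $e$. So all the $e_v$ are the same edge, which must be $e$. Thus $f\in N(e)$.
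\end{proof}

\begin{constr}\label{final}
For each $e\in\cH$ choose an index $v(e)\in e$ and an injection $\iota_e:\F_P^{j\nu-1}\to T_e$. Put
\[
U=(\F_P^{j\nu-1})^{\cH},\qquad\Omega=(\F_P^j)^{\cF},
\]
and let $d_1,d_2$ be the dimensions of these spaces over $\F_P$. For an index $v$ and for $\alpha\in U$, $\beta\in\Omega$, define $\omega_v(\alpha,\beta)\in\Omega$ as follows.
\begin{itemize}
\item If $v\in e\in\cH$, its restriction to $N(e)$ is $\iota_e(\alpha_e)$ when $v=v(e)$, and is zero otherwise.
\item If $v$ is free at $f$, its $f$-component is $\beta_f$.
\end{itemize}
Let $Z_1,Z_2$ be $\F_P$-spaces of dimensions $Rd_1-(j\nu-1)$ and $Rd_2-j(|\cF|-\nu)$. Choose independent uniformly random $\F_P$-linear maps $M_v:U\to Z_1$ and $M_v':\Omega\to Z_2$. In $G=G_2\times\Omega\times Z_1\times Z_2$, let $A$ be the set of all vectors
\[
a_v(\alpha,\beta)=\bigl(b_v,\ \omega_v(\alpha,\beta),\ M_v\alpha,\ M_v'\beta\bigr).
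\]
\end{constr}

The injections exist by Lemma \ref{local}(1), and $\omega_v$ is well defined by Lemma \ref{free}(1). With $d=d_1+d_2$ we have
\begin{equation}\label{sizes}
|A|\le KP^d,\qquad|G|=|G_2|P^{Rd+1}.
\end{equation}

\begin{prop}\label{almost}
For some choice of the linear maps, at least $(1-4\eps)|G|$ vectors of $G$ are $W$-combinations of $A$. Moreover, $|A|\le(R!\,|G|/|W|)^{1/R}$.
\end{prop}

\begin{proof}
For $e\in\cH$ and $w\in W$, write $w_v$ for the coefficient of $b_v$ in $w(e)$. Consider the map
\[
\Phi_{e,w}:(\alpha^v,\beta^v)_{v\in e}\longmapsto\sum_{v\in e}w_v\,a_v(\alpha^v,\beta^v).
\]
Its domain has $P^{Rd}$ elements. By (a), its values are $W$-combinations of $A$. The $G_2$-component of a value is $w(e)$. The restriction of its $\Omega$-component to $N(e)$ is
\begin{equation}\label{tile}
w_{v(e)}\,\iota_e\bigl(\alpha^{v(e)}_e\bigr)\in T_e .
\end{equation}

First we show that the images of the maps $\Phi_{e,w}$ are pairwise disjoint. Suppose that $(e,w)\ne(e',w')$ and $w(e)=w'(e')$. By (a) we have $e\ne e'$, so the two edges are adjacent. Their images are then disjoint by \eqref{tile} and Lemma \ref{local}(2).

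Next we show that $\Phi_{e,w}$ is injective with probability at least $1-4/P$. A uniformly random square matrix over $\F_P$ is singular with probability at most $2/P$. By \eqref{tile}, a value of $\Phi_{e,w}$ determines $\alpha_e^{v(e)}$. The other coordinates of the vectors $\alpha^v$ range over a space of dimension $\dim Z_1$, on which $\sum w_vM_v\alpha^v$ is a uniformly random linear map. If this map is invertible, then the $Z_1$-component determines all the $\alpha^v$.

After subtracting the contributions of the $\alpha^v$, we know the sums
\[
\sum_{v\in e,\ v\text{ free at }f}w_v\beta_f^v,\qquad f\in\cF\setminus N(e).
\]
None of these sums is empty, by Lemma \ref{free}(2). They involve disjoint sets of variables, so they are $j(|\cF|-\nu)$ independent linear conditions on the $\beta^v$. Their common kernel has dimension $\dim Z_2$. If $\sum w_vM_v'\beta^v$ is invertible on this kernel, then the $Z_2$-component determines all the $\beta^v$.

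Thus for some choice of the linear maps, the number of $W$-combinations of $A$ is at least
\[
\Bigl(1-\frac4P\Bigr)(1-\eps)\binom KR|W|P^{Rd}
=\Bigl(1-\frac4P\Bigr)(1-\eps)\frac\lambda P\,|G|\ge(1-4\eps)|G|,
\]
by \eqref{lambda} and \eqref{sizes}. The same two formulas give $|W||A|^R/R!\le(1+o(1))\lambda|G|/P\le|G|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{sizes}, the dimension of $G$ over $\F_q$ is congruent to $\dim G_1+\dim H'+\log_qP$ modulo $R$. Since $\dim H'$ can be any large integer, Proposition \ref{almost} is available in every residue class. Proposition \ref{lift} then gives
\[
\limsup_{n\to\infty}\frac{\sat(W,\F_q^n)}{q^{n/R}}\le\Bigl(\frac{R!}{|W|}\Bigr)^{1/R}+Rq(4\eps)^{1/R}.
\]
Let $\eps\to0$. The lower bound is Proposition \ref{count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ap}]
In (1) and (3) the forms are translation invariant. In (1) we have $|W|=3$, except in characteristic $3$, where the three forms coincide. In (3) we take all pairs $(\lambda,1-\lambda)$ with $\lambda\ne0,1$, so $|W|=q-2$. In (2) we take $W=\{(\lambda_1,\lambda_2),(\lambda_2,\lambda_1)\}$. If these two vectors are distinct and proportional, then their ratio is $-1$, so $W$ is admissible.
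\end{proof}

\section{Covering codes}

\begin{proof}[Proof of Theorem \ref{linear}]
A linear code has covering radius at most $R$ exactly if every vector of $\F_q^r$ is a linear combination of at most $R$ columns of its parity check matrix. So the upper bound is Theorem \ref{main} with $W=(\F_q^*)^R$. The lower bound follows from $V_q(\ell_q(r,R),R)\ge q^r$.
\end{proof}

Let $d_q(n,R)$ be the largest number of parts in a partition of the $q$-ary Hamming space of length $n$ into codes of covering radius at most $R$. Equivalently, it is the largest number of colours in a colouring in which every ball of radius $R$ contains all colours.

\begin{lemma}\label{concat}
Let $V_1,\dots,V_k$ be subgroups of a finite abelian group $G$, such that every element of $G$ lies in the sum of at most $R$ of them. If $|V_i|\le d_q(b,1)$ for all $i$ and $kb\le n$, then $d_q(n,R)\ge|G|$.
\end{lemma}

\begin{proof}
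Take $k$ disjoint blocks of $b$ coordinates. Colour the words on the $i$th block by the elements of $V_i$, so that every ball of radius $1$ contains all colours. Colour a word of length $n$ by the sum of the colours of its blocks. Changing at most one coordinate in block $i$ can add any prescribed element of $V_i$ to the colour. So every colour is reached with at most $R$ changes.
\end{proof}

The next lemma is a version of the theorem of \cite{KP} which is uniform in $q$.

\begin{lemma}\label{one}
As $n\to\infty$, we have $d_q(n,1)\ge(1-o(1))(q-1)n$, uniformly over all prime powers $q$.
\end{lemma}

\begin{proof}
Let $s\geq1$ be maximal such that $b=(q^s-1)/(q-1)\le n^{3/4}$. The cosets of the Hamming code show that $d_q(b,1)\ge q^s$. Let $p$ be the largest prime with $(p^2+p+1)b\le n$. Since $n/b\ge n^{1/4}$, the prime number theorem gives $p^2=(1-o(1))n/b$.

By maximality, $(q+1)b>n^{3/4}$. Hence $p^2<(q+1)n^{1/4}$, while $q^{2s}\ge q(q-1)b>q(q-1)n^{3/4}/(q+1)$. It follows that $p=o(q^s)$, uniformly in $q$.

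Put $u=\lfloor q^s/p\rfloor$. Apply Lemma \ref{concat}, with radius $1$, to the subgroups $L\times\Z_u$ of $\F_p^3\times\Z_u$, where $L$ runs over the $p^2+p+1$ one-dimensional subspaces of $\F_p^3$. This gives $d_q(n,1)\ge p^3u=(1-o(1))p^2q^s\ge(1-o(1))(q-1)n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{codes}]
Let $\delta>0$. Apply Theorem \ref{linear} over a large field $\F_Q$, which does not depend on $q$. We obtain vectors $h_1,\dots,h_k\in\F_Q^r$, with $k\ge R$, such that every vector is a combination of at most $R$ of them and
\[
(kQ)^R\le(1+\delta)R!\,Q^r .
\]
Let $q$ be a prime power and put $b=\lfloor n/k\rfloor$. Let $p$ be the largest prime with $Qp\le d_q(b,1)$. By Lemma \ref{one}, $p\ge(1-o(1))(q-1)n/(kQ)$, so $p>k$ for large $n$. The subgroups
\[
V_i=\F_Qh_i\times\F_p\,(1,i,\dots,i^{R-1})\le\F_Q^r\times\F_p^R
\]
satisfy the hypothesis of Lemma \ref{concat}, since Vandermonde matrices are invertible. Therefore
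\[
d_q(n,R)\ge Q^rp^R\ge\frac{1-o(1)}{1+\delta}\cdot\frac{((q-1)n)^R}{R!}\ge\frac{1-o(1)}{1+\delta}\,V_q(n,R),
\]
uniformly in $q$.

For an arbitrary alphabet size $q$, let $q'$ be the largest prime not exceeding $q$. Pulling back a colouring along a surjection between the alphabets shows that $d_q(n,R)\ge d_{q'}(n,R)$. Since $q'/q\to1$ as $q\to\infty$, the theorem follows.
\end{proof}

\section{Concluding remarks and open problems}

We have shown that, for a fixed field, the counting bound gives the true asymptotic size of the smallest saturating sets. Our sets contain many affine lines, so they are far from being progression free. They give no new upper bound for the minimum size $a(3\text{-AP},\F_q^n)$ of a complete $3$-AP free set, which is the other main function studied in \cite{CN}.

\begin{problem}
Is $a(3\text{-}\mathrm{AP},\F_q^n)=(1+o(1))\,\sat(3\text{-}\mathrm{AP},\F_q^n)$ for every fixed odd $q$?
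\end{problem}

The proof of Theorem \ref{main} needs the dimension to be extremely large in terms of $q$, $R$ and the error. In particular, it says nothing about saturating sets in planes, and it would be interesting to find the true order of the error term.

The proof of Theorem \ref{codes} uses that $q$ is a prime power only through Lemma \ref{one}. So a positive answer to the following question would extend the theorem to every fixed alphabet and every radius.

\begin{problem}
Is $d_q(n,1)=(1-o(1))(q-1)n$ for every fixed $q$, for instance for $q=6$?
\end{problem}

\end{document}
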